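\documentclass{amsart}

\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Map}{Map}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
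\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\title[The Atiyah--Jones conjecture for all simple gauge groups]{The Atiyah--Jones conjecture for projective surfaces and all simple gauge groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of instantons on a smooth projective surface has the same homotopy groups as the space of all connections, in a range that tends to infinity with the charge. This holds for every such surface, every simple structure group and every topological type. In particular, moduli spaces of stable principal bundles of large charge are irreducible, and we determine their fundamental groups and their rational cohomology in a range. The main new tool is a Lefschetz theorem for the Uhlenbeck compactification.
\end{abstract}

\maketitle
\tableofcontents

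\section{Introduction}
In this paper we prove a stability theorem for moduli spaces of instantons. Our model is the theorem of Kupers and Miller \cite{KM} on charged particles which collide according to local rules. They show that adding a particle is a homology equivalence in a range, and that configurations of large charge approximate a space of sections, even on a closed manifold.

An instanton of charge $k$ ought to behave like $k$ such particles. However, it need not be concentrated near points, and on a general $4$-manifold it cannot be assembled from local data. We show that on a projective surface the cohomology of low degree is detected where some charge has concentrated. This is enough to run a stability argument.

\subsection{The Atiyah--Jones conjecture}
Let $S$ be a smooth connected complex projective surface with an ample divisor $H$ and a base point $*$. Let $G$ be a connected complex algebraic group whose Lie algebra $\g$ is simple, with dual Coxeter number $h$. A topological $G$-bundle $E$ on $S$ is determined by a class $\xi\in H^2(S;\pi_1G)$ and its \emph{charge} $k=c_2(\ad E)/2h$. We fix $\xi$, so that $k$ runs through a coset of $\Z$ in $\Q$.

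Let $M_k$ be the moduli space of slope stable holomorphic $G$-bundles of this type, framed at $*$. For a K\"ahler metric in the class of $H$, it is also the moduli space of framed anti-self-dual connections with finite stabilizer \cite{DK,RS}. Let $\cB_k$ be the corresponding component of the based mapping space $\Map_*(S,BG)$. It has the weak homotopy type of the space of all framed connections modulo gauge, and this type does not depend on $k$. Forgetting the holomorphic structure gives a map $M_k\to\cB_k$.

\begin{theorem}\label{main}
For every $n$ there is a $k_0$ such that $M_k\to\cB_k$ is $n$-connected for all $k\geq k_0$.
\end{theorem}

Atiyah and Jones \cite{AJ} conjectured this for instantons on $S^4$, and the statement for other $4$-manifolds has since carried their name. Our proof does not give an explicit value of $k_0$.

\subsection{Earlier results}
Taubes \cite{Ta} proved a version in the limit $k\to\infty$ for arbitrary $4$-manifolds. For $S^4$ and $SU(2)$ the conjecture is a theorem of Boyer, Hurtubise, Mann and Milgram \cite{BHMM}, and other classical groups on $S^4$ were treated by Kirwan \cite{Ki} and Tian \cite{Ti}. In rank two, Hurtubise and Milgram \cite{HM} treated ruled surfaces and Gasparim \cite{Ga} treated rational surfaces. In these cases rational curves provide a description of the moduli space by particles.

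For vector bundles on an arbitrary surface, Gieseker and Li \cite{GL} and O'Grady \cite{OG} proved irreducibility for large charge, and Li \cite{Li2} computed the first two Betti numbers in rank two. Coskun and Woolf \cite{CW} formulated a related conjecture for the Betti numbers of moduli of sheaves. For general $G$, Balaji \cite{Ba} constructed the Uhlenbeck compactification algebraically and proved an existence theorem.

\subsection{Applications}
To our knowledge even the first part of the following is new for general $G$.

\begin{corollary}\label{applications}
Fix $n$, and let $k$ be sufficiently large.
\begin{enumerate}[(i)]
\item The moduli space $M_k/G$ of stable $G$-bundles is non-empty, irreducible and generically smooth of dimension $2hk-\chi(\cO_S)\dim G$.
\item The group $\pi_1(M_k)$ is the group of components of the based gauge group. If $S$ and $G$ are simply connected, it is $\Z/2$ when $S$ is spin and $G=Sp_{2r}$ with $r\geq1$, and it is trivial otherwise.
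\item In degrees $\leq n$, the ring $H^*(M_k/G;\Q)$ is free graded-commutative. Its generators are the slant products, of positive degree, of polynomial generators of $H^*(BG;\Q)$ with a basis of $H_*(S;\Q)$.
\end{enumerate}
\end{corollary}

\subsection{Structure of the paper}
In Section \ref{secgood} we show that badly behaved bundles have large codimension. For vector bundles, results of this kind are due to Donaldson \cite{Do1}, Zuo \cite{Zu}, Gieseker--Li and O'Grady. In Section \ref{secbubbles} we define stabilization maps and describe the Uhlenbeck space near a bubble.

Section \ref{seclefschetz} contains the Lefschetz theorem. Applying a Lefschetz theorem to theta functions of a curve in $S$ is an idea of Li \cite{Li2}. Producing bubbles by elementary transformations along a curve on which the bundle is unstable is an idea of O'Grady \cite{OG}. We extend both to all degrees and all groups.

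In Section \ref{secstable} we give a holomorphic proof of Taubes' theorem, in the form that we need for our stabilization maps. It is in the spirit of \cite{Do2} and \cite{Gr}. In Section \ref{secstability} we prove stability and deduce Theorem \ref{main}.

\section{Good bundles}\label{secgood}
In this section we introduce smooth open subsets $M^m_k\subset M_k$ and prove that they carry the homotopy groups of $M_k$ in a range.

\subsection{Definition and first properties}
Let $V$ be the sum of the non-trivial isotypic components of $\bigoplus_{j\leq\dim\g}\g^{\otimes j}$. It is a representation of $\mathrm{Aut}(\g)$. We write $E_V$ for the vector bundle associated to a $G$-bundle $E$. The letter $m$ always denotes an integer which is at least $m_0=\max(0,K_S\cdot H)$.

\begin{definition}
A holomorphic $G$-bundle $E$ is \emph{$m$-good} if $\Hom(L,E_V)=0$ for all line bundles $L$ with $L\cdot H\geq-m$. It is \emph{good} if it is $m_0$-good.
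\end{definition}

\begin{lemma}\label{goodprops}
Let $E$ be $m$-good.
\begin{enumerate}[(i)]
\item The bundle $\ad E$ is slope stable and $H^0(\ad E\otimes K_S)=0$. So $E$ is stable and unobstructed, and its automorphisms are central.
\item If $\ad E'\cong\ad E$ as vector bundles, then they are isomorphic as bundles of Lie algebras. In particular $E'$ is $m$-good, and there are finitely many such $E'$.
\item The charge of $E$ is bounded below by a function of $m$ that tends to infinity.
\end{enumerate}
\end{lemma}

\begin{proof}
A destabilizing subsheaf of rank $j$ gives a map $L\to\Lambda^j\ad E$ with $L\cdot H\geq0$ whose values are decomposable. They are also $G$-invariant, since $E$ is good. This contradicts the irreducibility of $\g$. Taking $L=K_S^{-1}$ gives the rest of (i).

In (ii), the bracket of $\ad E'$ is a section of $\Hom(\Lambda^2\ad E,\ad E)$. It is therefore $G$-invariant, and so a non-zero multiple of the bracket of $\ad E$.

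For (iii), let $a=\lfloor m/H^2\rfloor$ be large. Then $\ad E(aH)$ has neither $H^0$ nor $H^2$, and Riemann--Roch gives the bound.
\end{proof}

In a bounded family of vector bundles, the saturated line subsheaves of degree $\geq-m$ form a bounded family \cite[Lemma 1.7.9]{HL}. So the $m$-good bundles form a smooth Zariski open subset $M^m_k\subset M_k$. We write $N^m_k$ for the corresponding space of unframed bundles. The projection $p:M^m_k\to N^m_k$ is a principal bundle for the adjoint group.

\subsection{The codimension of the remaining bundles}
The \emph{number of moduli} of an irreducible algebraic family of bundles is the generic rank of its Kodaira--Spencer map. For polystable bundles of charge $k$ it is at most $h^1(\ad E)=2hk+O(1)$.

\begin{proposition}\label{codim}
For all $m$ and $c$, and all sufficiently large $k$, a family of polystable bundles of charge $k$ which are not $m$-good has at most $2hk-c$ moduli.
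\end{proposition}

\begin{proof}
Consider families with more than $2hk-c$ moduli. Below, ``bounded'' means bounded in terms of $S,H,G,m,c$. We must show that $k$ is bounded. We pass to the geometric generic point of a family. This gives a bundle $E$ over an algebraically closed field, whose derivations over $\C$ span a subspace $\mathcal T\subset H^1(\ad E)$ of bounded codimension.

Call torsion-free sheaves \emph{moderate} if their ranks and Harder--Narasimhan slopes are bounded. The bundles $E_V$ and $\ad E$ are moderate, being semistable of slope zero. So are duals and tensor products of moderate bundles. The same holds for kernels, images, and cokernels modulo torsion of maps between moderate sheaves. Moderate sheaves have bounded $h^0$ and $h^2$ \cite[Section 3.3]{HL}. The Bogomolov inequality for their Harder--Narasimhan factors and the Hodge index theorem give $\mathrm{ch}_2\leq O(1)-\epsilon\|c_1\|^2$, with $\epsilon>0$ fixed. Hence, by Riemann--Roch, a moderate bundle $I$ with bounded $h^1(I\otimes K_S)$ has bounded Chern classes, and so bounded $h^1(\End I)$.

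Let $W$ be $V$ or $\g$. Let $I\subset E_W$ be a non-zero moderate locally free subsheaf with $h^1(\End I)$ bounded. Let $I^+\subset\ad E$ be the image of $I\otimes E_W^\vee$ under the map dual to the action of $\g$. It is non-zero because $W$ has no invariants. We claim that $I^+$ lies in a moderate locally free subsheaf $I'\subset\ad E$ with $h^1(I'\otimes K_S)$ bounded.

A derivation of the ground field deforms the inclusion $I\to E_W$ along with $E$. So the image of $\mathcal T$ in $H^1(I^\vee\otimes E_W)$ comes from $H^1(\End I)$, and $H^1(\ad E)\to H^1(I^\vee\otimes E_W)$ has bounded rank. Its Serre dual is the composite
\[H^1(I\otimes E_W^\vee\otimes K_S)\to H^1(I^+\otimes K_S)\to H^1(\ad E\otimes K_S).\]
The cokernel of the first map embeds in $H^2$ of a moderate sheaf, so the second map has bounded rank.

Put $Q=(\ad E/I^+)\otimes K_S$. Let $Q'$ be the subsheaf generated by the sections of the torsion subsheaf of $Q$, and let $I'\otimes K_S$ be its preimage. The space $H^0(Q')$ has bounded codimension in $H^0(Q)$, so $H^1(I^+\otimes K_S)\to H^1(I'\otimes K_S)$ has bounded rank too. The sheaf $Q'$ is filtered by structure sheaves of subschemes of dimension $\leq1$, whose divisorial parts $D_j$ have bounded total degree. Thus $h^1(Q')\leq\sum h^1(\cO_{D_j})$ is bounded, and so is $h^1(I'\otimes K_S)$. Replacing $I'$ by its double dual does not increase this number. This proves the claim.

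Since $E$ is not $m$-good, we can apply the claim to a line bundle in $E_V$. We obtain a non-zero $I_1\subset\ad E$ to which the claim applies again. After twisting $I_1$ by an effective divisor, necessarily of bounded degree, we may assume that its inclusion vanishes at only finitely many points. Now apply the claim repeatedly to get $I_{j+1}\supset[I_j,\ad E]$.

Because $\g=[\g,\g]$ is irreducible, there is an $r$ such that products of $r$ elements of $\ad\g$ span $\End\g$. So $I_{r+1}$ has finite colength in $\ad E$, and being locally free it equals $\ad E$. Therefore $h^1(\ad E\otimes K_S)=2hk+O(1)$ is bounded.
\end{proof}

\begin{corollary}\label{goodconn}
For all $m$ and $n$, the inclusion $M^m_k\subset M_k$ is dense and $n$-connected when $k$ is large.
\end{corollary}

\begin{proof}
Suppose a complex space $X$ is locally defined by $c$ equations in a manifold of dimension $d+c$. If $Y\subset X$ is a closed analytic subset, then $(X,X\setminus Y)$ is $(d-\dim Y-1)$-connected \cite{HaL}. By deformation theory this applies to $M_k$ with $d=2hk+O(1)$. Now use Proposition \ref{codim}.
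\end{proof}

\section{Bubbles and stabilization maps}\label{secbubbles}
In this section we recall the Uhlenbeck compactification, define the maps which add a unit of charge, and show that bubbles at distinct points are independent.

We write $D(r)=\{|w|,|z|\leq r\}$ for a bidisk in a coordinate chart that contains $D(5)$. We use the same notation for a finite union of bidisks in disjoint charts. An \emph{operator} is a $\db$-operator $A$ on a smooth $G$-bundle. It is \emph{integrable} if its curvature $F_A$, a $(0,2)$-form, vanishes.

\subsection{The Uhlenbeck space}
Holomorphic bundles $E_\nu$ \emph{converge off a finite set} to $E$ if, on compact subsets of the complement of that set, there are smooth isomorphisms with $E$ under which the operators converge smoothly.

\begin{lemma}\label{unique}
\begin{enumerate}[(i)]
\item Suppose vector bundles $W_\nu$ converge off a finite set to $W$. After rescaling, any sequence of non-zero sections of $W_\nu$ has a subsequence converging to a non-zero section of $W$.
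\item Suppose $G$-bundles $E_\nu$ converge off a finite set to a good bundle $E$, and, using other isomorphisms, to a polystable bundle $E'$. Then along a subsequence the two systems of isomorphisms converge to an isomorphism $E\cong E'$. Up to scalars, the same is true for $\ad E_\nu$ and a second limit which is a slope semistable vector bundle of degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Surround the finite set by bidisks, and normalize the sections to have supremum $1$ outside $D(1)$. Their $\db$-derivatives in $W$ then tend to zero there. Each point of $D(2)\setminus D(1)$ lies on a coordinate disk that misses $D(1)$ and has boundary outside $D(2)$. By the Cauchy formula the supremum outside $D(2)$ is bounded below, and the sections are similarly bounded outside any smaller bidisk. Elliptic regularity and Hartogs' theorem give (i).

For (ii), apply (i) to the identity of $\ad E_\nu$. The limit is an isomorphism because $\ad E$ is stable. In the case of $G$-bundles, determinants show that no rescaling is needed.
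\end{proof}

An \emph{ideal bundle} of charge $k$ is a pair $(E,\zeta)$ of a polystable \emph{background} $E$ of charge $k-l$ and a \emph{cycle} $\zeta\in\Sym^lS$. The points of $\zeta$ are called \emph{bubbles}. Ideal bundles form a compact metrizable space \cite[Section 4.4]{DK}.

If $(E_\nu,\zeta_\nu)\to(E,\zeta)$, then $E_\nu$ converges to $E$ off a finite set. Moreover, the charge of $(E_\nu,\zeta_\nu)$ in a small ball around a point $x$, relative to $E$, is eventually the multiplicity of $x$ in $\zeta$. When $E$ is good, the converse follows from compactness and Lemma \ref{unique}.

Let $U_k$ be the closure of the set of good bundles, and let $U^m_k\subset U_k$ be the subset where the background is $m$-good. It is open by Lemma \ref{unique}(i). By Subsection \ref{secstabmaps}, it contains every ideal bundle with $m$-good background.

We use the algebraic Uhlenbeck space of vector bundles through the assignment $(E,\zeta)\mapsto(\ad E,2h\zeta)$. Its construction and theta functions are in \cite{Li1} and \cite[Section 8.2]{HL}. The comparison of topologies is in \cite{Li1} for rank two and \cite{GSTW} in general. These give the following.

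\begin{theorem}\label{algebraic}
There is a continuous surjection $\alpha:U_k\to Y_k$ onto a projective variety, algebraic on algebraic families, with the following properties.
\begin{enumerate}[(i)]
\item $\alpha(E,\zeta)=\alpha(E',\zeta')$ if and only if $\ad E\cong\ad E'$ as vector bundles and $\zeta=\zeta'$.
\item Let $C\in|aH|$ be smooth, with $a$ large. There are sections $\theta_1,\ldots,\theta_b$ of an ample line bundle on $Y_k$, with $b$ independent of $k$, such that for good $E$ some $\theta_j$ is non-zero at $\alpha(E,\zeta)$ exactly when $\zeta$ misses $C$ and $E|_C$ is semistable.
\end{enumerate}
\end{theorem}

By Lemma \ref{goodprops}(ii), $U_k^m$ is the full preimage of a Zariski open subset of $Y_k$. It is a finite covering of that subset. Indeed, the fibers consist of lifts of the structure group from $\mathrm{Aut}(\g)$ to $G$, and by Lemma \ref{unique} these extend uniquely to nearby points. Since $2h>2$, Proposition \ref{codim} gives
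\begin{equation}\label{smallboundary}
2hk-\dim\big(Y_k\setminus\alpha(U^m_k)\big)\to\infty\qquad\text{as }k\to\infty.
\end{equation}

\subsection{A gluing lemma}
We will correct almost integrable operators without changing them near the bubbles. For this reason no estimates depending on the bubbles are needed.

Let $A$ be a smooth integrable operator on $S\setminus D(\frac12)$, and put $\Omega=S\setminus D(1)$. Let $\mathcal Y$ be the space of $\ad$-valued $(0,2)$-forms of Sobolev class $L^2_4$ that vanish on $D(1)$. Let $\mathcal X$ be the Hilbert space of $\ad$-valued $(0,1)$-forms $a$ that vanish on $D(1)$, with both $a$ and $\db_Aa$ of class $L^2_4$. Perturbations of operators are always measured in this graph norm, locally on their domain.

\begin{lemma}\label{gluing}
Suppose $\ad\otimes K_S$ has no non-zero holomorphic section on $\Omega$. Then $\db_A:\mathcal X\to\mathcal Y$ is surjective. Consequently, as $A'$ ranges over the operators near $A$ that are integrable on $D(1)\setminus D(\frac12)$, the small $a\in\mathcal X$ for which $A'+a$ is integrable form a trivial bundle of balls. This holds uniformly for compact families of $A$.
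\end{lemma}

\begin{proof}
A form in $\mathcal Y$ is a sum of three forms in $\mathcal Y$. One has compact support in $\Omega$, one is supported in $D(2)\cap\{|w|\geq1\}$, and one is supported in $D(2)\cap\{|z|\geq1\}$. Near the corner $|w|=|z|=1$ we use a cutoff which is homogeneous of degree zero in $(|w|-1,|z|-1)$. Hardy's inequality shows that this decomposition is bounded.

The bundle is holomorphically trivial on $\{\frac12<|w|<4,\ |z|<4\}$. Apply the Cauchy transform in $z$ to the second summand and cut off in $2<|z|<3$. This gives a multiple of $d\bar w$ in $\mathcal X$ which solves the equation up to an error with compact support in $\Omega$. The third summand is treated symmetrically. To the compactly supported terms we apply a properly supported elliptic parametrix.

We obtain a bounded map $R:\mathcal Y\to\mathcal X$ such that $\db_AR-1$ takes values in smooth forms supported in a fixed compact subset of $\Omega$. It is therefore compact, and $\db_A$ has closed range. A functional that annihilates the range restricts, on test forms, to a holomorphic section of $\ad\otimes K_S$ on $\Omega$. So it vanishes on the image of $\db_AR-1$, and hence everywhere.

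The rest is the implicit function theorem for $a\mapsto F_{A'}+\db_{A'}a+\frac12[a,a]\in\mathcal Y$.
\end{proof}

By Hartogs' theorem the hypothesis holds for good bundles, and for the trivial bundle on $\PP^2$.

\subsection{Stabilization maps}\label{secstabmaps}
Let $e\in\g$ be a root vector for a long root. Let $f(w)$ be a monic polynomial with roots in $|w|<\frac14$, and let $c\neq0$. Glue the trivial bundles on $\{f\neq0\}$ and $\{z\neq0\}$ by $\exp(ce/fz)$. In the copy of $SL_2$ belonging to $e$ we have
\[\begin{pmatrix}1&c/fz\\0&1\end{pmatrix}=\begin{pmatrix}f/c&0\\-z&c/f\end{pmatrix}^{-1}\begin{pmatrix}f/c&1/z\\-z&0\end{pmatrix}.\]
So the result extends to a bundle $B(f,c)$ on the whole bidisk, depending holomorphically on $(f,c)$. A fixed cutoff function trivializes it outside $D(\frac12)$, with operator of the form $\db+c\,b_f$. Relative to this trivialization its charge is $\deg f$.

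\begin{definition}
Let $E_\tau$ be a continuous family of good bundles with holomorphic trivializations on $D(5)$. A \emph{bubbling} of it is a continuous family of integrable operators $A_{\tau,c}$ on $S\setminus D(\frac12)$, defined for $c\geq0$ near zero. We require that $A_{\tau,0}$ is the operator of $E_\tau$, and that $A_{\tau,c}=\db+c\,b_f$ on $D(1)\setminus D(\frac12)$. For $c>0$ we fill in the bidisk with $B(f,c)$.
\end{definition}

As $c\to0$ these bundles converge to $(E_\tau,\{f=z=0\})$. By Lemma \ref{gluing}, bubblings exist and their germs at $c=0$ are unique up to contractible choice.

The same is true for families of ideal bundles with no bubbles in $D(5)$. Here we ask that $A_{\tau,c}=A_{\tau,0}$ near the cycle, locally uniformly in $\tau$. Locally in $\tau$ this is Lemma \ref{gluing}, with additional small bidisks around the cycle. The local choices are contractible, so they can be made globally.

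Up to contractible choice, a trivialization on a bidisk is a frame at its center. For framed bundles we obtain one by transporting the framing along an arc from $*$. Taking $f=w$ in a bidisk centered at $x$, and $c$ small, defines the \emph{stabilization map}
\[t_x:M^m_{k-1}\to M^m_k.\]
The uniqueness of bubblings has the following consequences.
\begin{enumerate}[(S1)]
\item The homotopy class of $t_x$ does not depend on $x$, the bidisk or $e$.
\item Bubbling in several disjoint bidisks at once is canonically homotopic to doing so in any order: let the parameters $c$ tend to zero at different rates. Thus $t_y$ commutes with $t_x$ for $y\neq x$. If we replace $t_x$ by the inclusion into its mapping cylinder, $t_y$ becomes a map of pairs $(M^m_{k-1},M^m_{k-2})\to(M^m_k,M^m_{k-1})$.
\item Any bubbling of total degree $l$ away from $x$ is homotopic to $t_y^l$, also as a map of pairs. To see this, deform each $f$ to have simple roots and expand $1/f$ in partial fractions. This exhibits a bubbling of degree one at each root.
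\item Without the integrability condition, the same construction gives weak equivalences $\cB_{k-1}\to\cB_k$, namely the action of a generator of $\pi_4BG$. They are compatible with all the maps and homotopies above.
\end{enumerate}

\subsection{Local structure}
Let $\cI_l$ be the space of holomorphic bundles on the open unit bidisk, equipped with a cycle in the interior of $D(\frac12)$ and a trivialization outside $D(\frac12)$, of total relative charge $l$. The trivialization need not be holomorphic. Its operator is required to be the restriction of a possibly non-integrable operator defined beyond $D(1)$, and such restrictions carry the quotient topology. A sequence converges if these operators converge and the bundles converge off a finite set with the correct local charges. The base point is the trivial bundle with cycle $l\cdot0$.

\begin{proposition}\label{local}
Let $q=(E,\sum l_jx_j)\in U^m_k$ with the $x_j$ distinct, and let $l=\sum l_j$. Near $q$ there is a trivial bundle $\cU\to U^m_k$, with locally contractible fiber, such that the following hold.
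\begin{enumerate}[(i)]
\item Restriction to bidisks around the $x_j$ identifies the germ of $\cU$ with that of $B\times\prod_j\cI_{l_j}$, where $B$ is a ball.
\item The inclusion of $N^m_{k-l}\times\Sym^lS$ lifts near $q$ to a product of maps $N^m_{k-l}\to B$ and $\Sym^lS\to\prod_j\cI_{l_j}$.
\item The point $q$ has arbitrarily small neighborhoods whose intersection with $N_k^m$ is connected.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cU$ consist of the ideal bundles near $q$ together with an identification with $E$ over $S\setminus D(\frac12)$, locally of class $L^2_5$. The slice theorem and Lemma \ref{unique} show that it is a principal bundle for the gauge group of $S\setminus D(\frac12)$ modulo the center. This group is locally contractible.

A surjection of Fr\'echet spaces has a continuous section. So operators on $D(1)\setminus D(\frac12)$ can be extended continuously to the rest of $S$, with the trivial one extending to that of $E$. Now (i) is Lemma \ref{gluing}. For (ii), trivialize the nearby backgrounds holomorphically on the bidisks.

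For (iii) it suffices to join two bundles in $\cI_l$, close to the base point and with empty cycle, by a path of such bundles. Glue both into the trivial bundle on $\PP^2$. After a small change of gauge, the results are trivial on the line at infinity and smoothly close to the trivial bundle on a large compact subset of $\PP^2\setminus\{0\}$. Contracting $\C^2$ towards the origin preserves this, because the self-maps $v\mapsto v/\lambda$ of $\PP^2\setminus\{0\}$ extend smoothly to $\lambda=0$.

The space of $G$-bundles of charge $l$ on $\PP^2$, trivialized on the line at infinity, is connected \cite{BFG}. Join the two bundles by a path in this space. After a sufficiently strong contraction, the whole path restricts to a path near the base point of $\cI_l$.
\end{proof}

\begin{remark}\label{kunneth}
Apply (i) to a single bubble. It shows that, after multiplication by locally contractible factors, $\cI_l$ is a germ of a complex variety. So the usual K\"unneth formulas hold in these charts for direct images and restrictions along subvarieties defined by conditions on the cycle. By (ii), a complex obtained from a local system by such operations is, on $N^m_{k-l}\times\Sym^lS$, locally pulled back from $\Sym^lS$.
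\end{remark}

\section{A Lefschetz theorem for the Uhlenbeck space}\label{seclefschetz}
In this section we prove that cohomology of low degree is detected on the ideal bundles with a bubble on a fixed curve.

\subsection{Statement of the result}
Fix $x\in S$. Let $\iota_0:N^m_k\to U^m_k$ be the inclusion, and let $\iota_1:N^m_{k-1}\to U^m_k$ send $E$ to $(E,x)$. Local systems are local systems of arbitrary abelian groups.

Call a complex on $U^m_k$ \emph{admissible} if it is a finite iterated extension of complexes $R\iota_{0*}\cL[-a]$ and $R\iota_{1*}\cL[-a]$, with $\cL$ a local system and $a\geq0$. By Remark \ref{kunneth} its cohomology sheaves are locally constant on every $N^m_{k-l}\times\{\zeta\}$.

For a smooth curve $C\in|aH|$, let $Z\subset U_k$ be the closed subset of ideal bundles with a bubble on $C$.

\begin{theorem}\label{lefschetz}
Fix $n$, and let $C$ have sufficiently large degree. For every $m$ and all sufficiently large $k$, the restriction
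\[H^i(U^m_k;\cR)\to H^i(Z\cap U^m_k;\cR)\]
is injective for all $i\leq n$ and all admissible $\cR$.
\end{theorem}

The complement of $Z$ is the union of an open part $U^{ss}$, where the background is semistable on $C$, and the remaining part $U^{us}$. We treat these separately. For a locally closed subset $X$, we write $\cR_X$ for the restriction of $\cR$ to $X$, extended by zero.

\subsection{Background on depth}
A weakly constructible complex on a variety has \emph{depth $\geq d$} if it lies in ${}^pD^{\geq d}$ for the middle perversity. We use the following standard facts. They need no finiteness assumption on the stalks; see \cite[Section 10.3]{KS} and \cite[Chapter 6]{Sc}.
\begin{enumerate}[(D1)]
\item A local system on a smooth variety of dimension $d$ has depth $\geq d$. Smooth pullback raises depth by the relative dimension. Restriction to a subset locally defined by $c$ equations lowers it by at most $c$.
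\item Lower bounds on depth are preserved by $Rf_*$ for quasi-finite $f$, and by extension by zero along an affine open immersion.
\item On an affine variety, a complex of depth $\geq d$ has $H^i_c=0$ for $i<d$.
\item Removing a closed subvariety of dimension $c$ does not change the cohomology of a complex of depth $\geq d$ in degrees $<d-c-1$.
\end{enumerate}

\begin{proposition}\label{semistable}
For fixed $C,m,n$ and large $k$, we have $H^i(U^m_k;\cR_{U^{ss}})=0$ for $i\leq n$.
\end{proposition}

\begin{proof}
Let $\cK$ be the direct image of $\cR$ on $Y_k$. It has depth $\geq2hk-O(1)$. Let $Y_J$ be the affine open set where $\theta_j\neq0$ for all $j$ in a non-empty set $J$. The complex $\cK_{Y_J}$ satisfies the same depth bound, and by (D3) it has no cohomology on $Y_k$ in degrees $\leq n+b$. By (D4) and \eqref{smallboundary} the same holds on $\alpha(U^m_k)$. The claim follows from the Mayer--Vietoris spectral sequence of the cover of $U^{ss}$ by the $b$ sets $\{\theta_j\neq0\}$.
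\end{proof}

\subsection{The complex of destabilizing reductions}
Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights. For a non-empty set $T$ of indices, let $P_T$ be the standard parabolic subgroup whose Levi factor has simple roots $\{\alpha_i\}_{i\notin T}$.

A reduction $\rho$ to $P_T$ of a $G$-bundle $F$ on $C$ has a degree $\mu$. It is the rational coweight, central in the Levi factor, for which $\langle\mu,\omega_i\rangle$ is the degree of the associated line bundle for each $i\in T$. We call $\rho$ \emph{destabilizing} if all these degrees are positive. We write $\mu\leq\mu'$ if $\mu'-\mu$ is a non-negative combination of simple coroots.

We recall two facts, valid for reductive groups \cite{Be,Sch}.
\begin{itemize}
\item The Harder--Narasimhan reduction is the unique one with semistable Levi bundle and $\langle\mu,\alpha_i\rangle>0$ for $i\in T$. Every reduction has degree at most that of the Harder--Narasimhan reduction, with equality only if it refines it.
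\item A sequence of reductions of degree $\mu$ has a subsequence converging off a finite set to a reduction of degree $\geq\mu$. The convergence is uniform if the degree is $\mu$.
\end{itemize}

Let $\Sigma_T(F)$ be the compact space of destabilizing reductions to $P_T$, with the topology of convergence in measure. It is a quotient of a closed subset of a Quot scheme of $\ad F$. Let $\Delta_T$ be the simplex with vertex set $T$. Let $\Sigma(F)$ be obtained by gluing the spaces $\Sigma_T(F)\times\Delta_T$ along the maps which coarsen a reduction.

\begin{lemma}\label{acyclic}
The space $\Sigma(F)$ is empty if $F$ is semistable, and has the cohomology of a point otherwise.
\end{lemma}

\begin{proof}
This is a form of Langlands' combinatorial lemma. Given $\rho$, let $\rho^+$ be its refinement by the Harder--Narasimhan reduction of its Levi bundle. Partition $\Sigma(F)$ according to the type $P_J$ and degree $\mu$ of $\rho^+$. There are finitely many parts.

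A limit of reductions $\rho_\nu^+$ refines the limit of the $\rho_\nu$. So under specialization $\mu$ increases, or $\mu$ is unchanged and $J$ can only shrink. If both are unchanged, then $\rho_\nu^+$ converges uniformly to $\rho^+$. Hence the parts are the strata of a closed filtration.

Each stratum is a product of two factors. The first is the space of $P_J$-reductions of degree $\mu$ with semistable Levi bundle. The second is the union of the interiors of the simplices $\Delta_T$ with $T\neq\emptyset$ and $T_-\subset T\subset T_+$, where
\[T_-=\{i\in J\mid\langle\mu,\alpha_i\rangle\leq0\},\qquad T_+=\{i\in J\mid\langle\mu,\omega_i\rangle>0\}.\]

We have $\|\mu\|^2=\sum_{i\in J}c_i\langle\mu,\alpha_i\rangle\langle\mu,\omega_i\rangle$ with all $c_i>0$. So $T_-=T_+$ would force $\mu=0$, and then $J=T_-=T_+=\emptyset$, which is absurd. If $T_-\neq\emptyset$, a non-empty stratum therefore has a half-open interval as a factor, and its compactly supported cohomology vanishes. If $T_-=\emptyset$, then $\rho^+$ is the Harder--Narasimhan reduction of $F$ and $T_+=J$. This gives exactly one stratum when $F$ is unstable, and it is a closed simplex.
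\end{proof}

\subsection{Spaces of sections}
The next lemma is a form of bend-and-break in higher cohomological degrees.

\begin{lemma}\label{sections}
Let $W$ be a vector bundle of rank $r$ on $C$, and let $X\subset\PP(W)$ be closed and smooth over $C$. Let $\Gamma$ be the space of sections $s$ of $X$ of a fixed degree, and suppose that $\chi(s^*T_{X/C})\geq d$ for all of them. Then $H^i_c(\Gamma;\cL)=0$ for every local system $\cL$ and $i<d/r-1$.
\end{lemma}

\begin{proof}
By deformation theory and (D1), $\cL$ has depth $\geq d$. Regard a section as a line bundle $L$ with a map $\phi:L\to W$, and take the closure of $\Gamma$ in the projective scheme of all invertible subsheaves of this degree. Fix $o\in C$, and let $Q$ be the open part of this closure where $\phi(o)\neq0$. Then $\Gamma\subset Q$ is the locus where $\phi$ has no zeros. Let $\cK$ be the direct image of $\cL$ on $Q$.

The variety $Q$ is covered by the $r$ open sets on which a given coordinate of $\phi(o)$ is non-zero. These are affine. To see this, embed $W$ as a subbundle of a sum of copies of one line bundle, with first component inducing the given coordinate at $o$. The divisor $D$ of the first component of $\phi$ lies in the affine variety $\Sym^{\deg D}(C\setminus o)$, and the other components are sections of $\cO(D)$.

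Let $Q_j\subset Q\times(C\setminus o)^j$ be defined by $\phi(x_1)=\cdots=\phi(x_j)=0$. These spaces form the \v Cech nerve of a finite surjection onto $Q\setminus\Gamma$. So there is a spectral sequence
\[H^a_c(Q_j;\cK)\Rightarrow H^{a+j}_c(\Gamma;\cL),\qquad j\geq0.\]
Its terms vanish for $a<0$. By (D1), (D3) and Mayer--Vietoris they also vanish for $a<d-rj-r$.
\end{proof}

\subsection{Hecke transforms}
Fix $T$ and put $P=P_T$. Let $E$ be a bundle on $S$ with a reduction $\rho$ of $E|_C$ to $P$. Equivalently, we have a torsor under the sheaf $\cP$ of maps to $G$ that send $C$ into $P$. This is the parahoric group along $C$ with simple roots $\{\alpha_i\}_{i\notin T}$.

Adjoin the affine simple root $\alpha_0$ to obtain a larger parahoric group $\cP'$. Concretely, let $z$ be a local equation of $C$, and let $\eta$ be a rational coweight in the corresponding face of the alcove. Then $\cP'$ consists of the maps $g$, meromorphic along $C$, for which $z^\eta gz^{-\eta}$ is holomorphic in a root of $z$; compare \cite{BS}. Evaluating this expression on $C$ maps $\cP'$ onto the sheaf of maps from $C$ to a reductive group. The subgroup $\cP$ is the preimage of a maximal parabolic subgroup.

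So the reductions of the induced $\cP'$-torsor to $\cP$ are the sections $s$ of a bundle $X\to C$ of flag varieties of Picard number one. Each $s$ gives a pair $(E_s,\rho_s)$ with $E_s=E$ off $C$, which we call a \emph{Hecke transform} of $(E,\rho)$. This is an equivalence relation. We need three properties.
\begin{enumerate}[(H1)]
\item The fiber of $X$ embeds in the affine Grassmannian of $G$, and this induces an isomorphism on $\pi_2\cong\Z$. So the charge of $E_s$ determines the homotopy class of $s$, and hence the degree of $\rho_s$. The section $s$ is determined by the subsheaf $\ad E_s\subset\ad E(*C)$.
\item Let $s_0$ correspond to $(E,\rho)$, and let $\mathfrak z$ be the center of the nilradical of the Lie algebra of $P$. The affine roots of $\cP'$ not occurring in $\cP$ are those of $z^{-1}\mathfrak z$. Hence $s_0^*T_{X/C}=\mathfrak z_\rho\otimes\cO_C(C)$. The character $\det\mathfrak z$ is dominant, since $\det\mathfrak z$ is a $P$-stable line in a representation of $G$. If $\rho$ is destabilizing, it follows that
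\[\chi(s_0^*T_{X/C})\geq C^2+1-g(C)=\tfrac12(C^2-K_S\cdot C).\]
\item Let $\widehat E_V\subset E_V(*C)$ be the $\cP'$-submodule generated by $E_V$. It is locally free, and it is the same for all Hecke transforms. There is a constant $c_0$, depending only on $G$, with $E_V\subset\widehat E_V\subset E_V(c_0C)$.
\end{enumerate}

\begin{proposition}\label{unstable}
Fix $n$, and let $C$ have sufficiently large degree. For each $m$ there is an $m'$, independent of $k$ and $\cR$, such that $H^i(U^m_k;\cR_{U^{us}})\to H^i(U^{m'}_k;\cR_{U^{us}})$ is zero for $i\leq n$.
\end{proposition}

\begin{proof}
We may assume $m\geq2c_0\,C\cdot H$.

\emph{Step 1: a compactness property.} Suppose $(E_\nu,\zeta_\nu)\to(E,\zeta)$ in $U^m_k$. A subsequence of the stable bundles $\ad E_\nu$ converges, in a flat family, to a Gieseker semistable sheaf. By Lemma \ref{unique} this agrees off a finite set with the given convergence to $\ad E$. Relative Quot schemes are proper. So subsheaves of $\ad E_\nu|_C$ with degree bounded below have a subsequence converging off a finite set. The same holds for sheaves between $\ad E_\nu(-c_0C)$ and $\ad E_\nu(c_0C)$ with bounded Chern classes. This applies to destabilizing reductions, and to sections defining Hecke transforms of bounded charge.

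\emph{Step 2: reduction to one parabolic subgroup.} Let $\Sigma_T$ be the space of triples $(E,\zeta,\rho)$, where $(E,\zeta)\in U^m_k\setminus Z$ and $\rho\in\Sigma_T(E|_C)$. Let $\overline\Sigma_T$ be obtained by adding all limits over $Z\cap U^m_k$ as in Step 1. The limiting reductions need not be destabilizing. This space is a quotient of a closed subset of a relative Quot scheme by a closed equivalence relation. It is locally compact, metrizable and proper over $U^m_k$.

By Lemma \ref{acyclic} and proper base change, $\cR_{U^{us}}$ has a finite filtration whose graded pieces are the direct images from $\overline\Sigma_T$ of the complexes $\cR_{\Sigma_T}[1-|T|]$. The number of pieces depends only on $G$, so we may increase $m$ once for each piece. It suffices to prove the proposition for $H^i(\overline\Sigma_T;\cR_{\Sigma_T})$.

Let $\Sigma'\subset\overline\Sigma_T$ be the subset where $\Hom(L,\widehat E_V)=0$ whenever $L\cdot H\geq-m$. It is open by Lemma \ref{unique}(i). By (H3) it contains the preimage of $U_k^{m'}$ for $m'=m+c_0\,C\cdot H$. We will show that $H^i(\Sigma';\cR_{\Sigma_T})=0$ for $i\leq n$.

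\emph{Step 3: a proper quotient.} Declare two points of $\Sigma'$ equivalent if their pairs $(E,\rho)$ are Hecke transforms of each other and their cycles agree off $C$. Suppose that $y_\nu\to y$ in $\Sigma'$, and that $y_\nu'$ is equivalent to $y_\nu$. By Step 1, a subsequence of the pairs $(E'_\nu,\rho'_\nu)$ converges off a finite set to a Hecke transform of the pair underlying $y$. This transform is $m$-good by (H3). By Lemma \ref{unique} it is the background of any limit in $U_k$. So a subsequence of $y'_\nu$ converges in $\Sigma'$ to a point equivalent to $y$.

Thus the equivalence relation is closed and its projections are proper. The quotient is locally compact Hausdorff and the quotient map is proper. By proper base change it remains to show that $H^i_c(\Gamma;\cR)=0$ for $i\leq n$, where $\Gamma$ is the intersection of an equivalence class with $\Sigma_T$.

\emph{Step 4: the fibers.} Suppose $(E,\zeta,\rho)\in\Gamma$. By (H1) and (H3), the points of $\Gamma$ are exactly the $(E_s,\zeta,\rho_s)$ with $s$ of the same degree as $s_0$. Different sections give different points. Indeed, an isomorphism $E_s\cong E_{s'}$ induces a section of $\End(\ad E)(2c_0C)$. It is scalar because $E$ is $m$-good, and it preserves the bracket, so it is the identity. By Step 3, convergence in $\Gamma$ implies convergence of sections off a finite set, and this is uniform as no degree is lost.

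So $\Gamma$ is the space of sections of $X$ of this degree. It maps into a single $N^m_{k-l}\times\{\zeta\}$, so the cohomology sheaves of $\cR$ are local systems on it, in degrees $\geq0$. Embed $X$ by its relative anticanonical bundle, so that $r$ in Lemma \ref{sections} is bounded in terms of $G$. By (H2) that lemma gives the vanishing once the degree of $C$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lefschetz}]
A class vanishing on $Z$ lifts to $H^i(U^m_k;\cR_{U_k\setminus Z})$. By Proposition \ref{unstable}, the restriction of the lift to $U^{m'}_k$ comes from $H^i(U^{m'}_k;\cR_{U^{ss}})$. For large $k$ this group is zero by Proposition \ref{semistable}. So the class vanishes on $U^{m'}_k$. For large $k$, restriction from $U^m_k$ to $U^{m'}_k$ is injective on $H^i(-;\cR)$ by (D4) and \eqref{smallboundary}.
\end{proof}

\section{The stable homotopy type}\label{secstable}
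In this section we identify the limit of the moduli spaces under stabilization.

\begin{theorem}[cf.\ Taubes]\label{stable}
The map $\mathrm{hocolim}_{t_y}M^m_k\to\mathrm{hocolim}_{t_y}\cB_k$ is a weak equivalence.
\end{theorem}

We start with an observation. Let $\pi$ be a holomorphic submersion from an open subset of $S$ to a curve, whose fibers have no compact components. For a form $a=u\,d\bar\pi$ we have $[a,a]=0$, and $\db_Aa=-F_A$ is a linear $\db$-equation for $u$ along each fiber.

On a compact Riemann surface with no closed components this equation has a bounded linear solution operator. This remains so if $u$ is required to vanish at finitely many points. Such an operator persists smoothly for nearby fibers and nearby $A$, and solutions can be combined by partitions of unity in these parameters. So near any compact set we can find $a$, continuously in $A$ and zero for integrable $A$, with
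\begin{equation}\label{fiberwise}
F_{A+sa}=(1-s)F_A\qquad\text{for all }s\in[0,1].
\end{equation}

\begin{proof}[Proof of Theorem \ref{stable}]
A map $(D^i,S^{i-1})\to(\cB_k,M^m_k)$ is represented by smooth operators $A_\tau$, $\tau\in D^i$, on a fixed framed bundle. We may take them to be integrable and $m$-good for $\tau$ near $S^{i-1}$. By Corollary \ref{goodconn} it suffices to show that, for some arbitrarily large $l$, the image of this map under $t_y^l$ is trivial as a map to $(\cB_{k+l},M_{k+l})$.

\emph{Step 1: general position on a curve.} Let $C\in|aH|$ be smooth of large genus $g$. Consider the following condition on a $G$-bundle $F$ on $C$:
\[\text{$F$ is stable and $H^0(C;\ad F\otimes K_S)=0$.}\tag{$*$}\]
For large $a$ it holds for $A_\tau|_C$ when $\tau$ is near $S^{i-1}$, by Bogomolov's restriction theorem \cite[Theorem 7.3.5]{HL} and Serre vanishing.

The locus where it fails has codimension tending to infinity with $a$. For stability this is standard \cite{AB}. Suppose $F$ is stable and $\phi$ is a non-zero section of $\ad F\otimes K_S$, so that $K_S\cdot C\geq0$. The stratum through $F$ on which $h^0(\ad F\otimes K_S)$ is constant has codimension at least the rank of $[\phi,-]$ on $H^1(\ad F)$. The dual map is
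\[H^0(\ad F\otimes K_C\otimes K_S^{-1})\to H^0(\ad F\otimes K_C).\]
Its kernel consists of the sections of a bundle of rank $<\dim\g$ with slopes $\leq2g-2$. So the kernel has dimension at most $g(\dim\g-1)$, and the rank is at least $g-(1+K_S\cdot C)\dim\g$.

Hence, after a perturbation in the interior of $D^i$, all $A_\tau|_C$ satisfy $(*)$. The condition is open in the $L^4$-topology on operators. It implies stability for a holomorphic bundle on $S$. Applied to the curves near $C$, it also gives the hypothesis of Lemma \ref{gluing} whenever $\Omega\supset C$.

\emph{Step 2: integrability outside finitely many bidisks.} Choose a general Lefschetz pencil $\pi$ whose base points and critical points miss $C$ and $*$. Surround these points by small bidisks. Add to $A_\tau$ a form $a$ as in \eqref{fiberwise}, cut off inside $D(\frac14)$. This makes all $A_\tau$ integrable outside $D(\frac14)$, and changes nothing for $\tau$ near $S^{i-1}$.

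We can also preserve $(*)$. Fix one solution. Away from small disks around the critical values of $\pi|_C$, replace it by a solution vanishing on $C$, interpolating with a cutoff function of $\pi$. As these disks shrink, $a|_C$ stays bounded and its support has measure tending to zero.

\emph{Step 3: a factorization.} We now work in one of the bidisks. Applying \eqref{fiberwise} to the coordinate $w$ gives operators $A_{\tau,s}$ on $D(4)$ with $A_{\tau,1}=A_\tau$. They are all integrable outside $D(\frac14)$, and $A_{\tau,0}$ is integrable everywhere.

We use the parametric Oka--Grauert principle \cite{Ca}. It says that a continuous trivialization of a compact family of holomorphic $G$-bundles on a Stein manifold can be deformed to a holomorphic one, relative to a subcomplex of parameters where it is already holomorphic. Trivialize $A_{\tau,0}$ on the interior of $D(4)$. Extend this to trivializations of $A_{\tau,s}$ on each of $\{|w|>\frac14\}$ and $\{|z|>\frac14\}$, constant in $s$ for $\tau$ near $S^{i-1}$. The transition function $\gamma_{\tau,s}$ is a holomorphic map from a product of two annuli to $G$. It equals $1$ if $s=0$ or $\tau\in S^{i-1}$.

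The conjugates of $e$ span $\g$, so their exponentials give coordinates near $1\in G$. Shrink the annuli slightly and subdivide the interval of $s$. This gives
\[\gamma_{\tau,s}=\exp(u_1e_1)\cdots\exp(u_re_r).\]
Here each $e_j$ is conjugate to $e$. Each $u_j$ is holomorphic, depends continuously on $(\tau,s)$, and vanishes if $s=0$ or $\tau\in S^{i-1}$.

\emph{Step 4: rational approximation.} On $\{\frac25\leq|w|,|z|\leq\frac52\}$ we approximate $u_1,u_2,\ldots$ in turn by functions
\[v_j=q_j(z)\sum_\beta\frac{c_\beta(\tau,s)}{(w-w_\beta)(z-z_\beta)}.\]
The polynomial $q_j$ is the product of $(z-z_\beta)^2$ over the poles of $v_1,\ldots,v_{j-1}$ with $|z_\beta|<\frac13$. To find $v_j$, take Riemann sums in the Cauchy formula for $u_j/q_j$. We use outer radius $3$, and inner radii that increase with $j$ and stay below $\frac13$. Perturb the poles so that, over all $j$, the $w_\beta$ are distinct and the $z_\beta$ are distinct.

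Call a term \emph{inner} if $|w_\beta|,|z_\beta|<\frac13$. Add a large constant to the coefficient of each inner term, and compensate by a new term with the opposite constant and very nearby poles. Then the inner coefficients never vanish. The added constants contribute a small function to $v_j$, and this is all of $v_j$ if $s=0$ or $\tau\in S^{i-1}$.

Glue the trivial bundles on $\{w\neq w_\beta\text{ for all }\beta\}$ and $\{z\neq z_\beta\text{ for all }\beta\}$ by $\gamma'=\prod_j\exp(v_je_j)$. We claim that the result extends over $D(2)$, continuously in $(\tau,s)$, with one unit of charge for each inner term.

Near an inner point $(w_\beta,z_\beta)$ the bundle is a copy of $B(w,c)$ with $c\neq0$, because the other factors are regular. Near $(w_\beta,z_{\beta'})$ with $\beta\neq\beta'$, it suffices to write $\gamma'$ as a map regular off $\{w=w_\beta\}$ times a map regular off $\{z=z_{\beta'}\}$. This is clear if the factor containing $\beta$ precedes or equals the one containing $\beta'$. Otherwise, move the term $\beta$ to the left of the term $\beta'$ by conjugation. As $(\ad e)^3=0$, conjugation introduces a pole of order at most two along $z=z_{\beta'}$, and $q_j$ cancels it. This proves the claim.

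\emph{Step 5: conclusion.} Since $\gamma'$ is close to $\gamma$, the new bundle can be identified with the old one over $D(2)\setminus D(\frac12)$ so that its operator is as close to $A_{\tau,s}$ as we like. For $s=1$, interpolate between the two operators on $D(2)\setminus D(1)$ and correct by Lemma \ref{gluing}. The accuracy needed depends only on the family obtained in Step 2. By $(*)$ we get a map $D^i\to M_{k+l}$. Here $l$ is the total number of inner terms, which may be taken arbitrarily large.

Now move $s$ from $1$ to $0$. This is a homotopy in $\cB_{k+l}$ that is constant on $S^{i-1}$. Then scale the remaining coefficients towards zero. Over $S^{i-1}$ the function $\gamma'$ stays close to $1$, so Lemma \ref{gluing} keeps this homotopy inside $M_{k+l}$. We end with a bubbling of the original map of pairs at $l$ distinct points. By (S3) and (S4) this is its image under $t_y^l$.
\end{proof}

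\section{Stability}\label{secstability}
We now prove that the stabilization maps are highly connected and deduce the results of the introduction. For a local system $\cL$ on $M^m_k$, write
\[H^i_k(\cL)=H^i(M^m_k,M^m_{k-1};\cL)\]
for the relative cohomology of $t_x$. We use the same notation for complexes with locally constant cohomology sheaves.

\begin{theorem}\label{stability}
For each $i$ and $m$, and all sufficiently large $k$, we have $H^i_k(\cL)=0$ for every local system $\cL$.
\end{theorem}

\subsection{Filtering by the charge on a curve}
On $U^m_k$ put
\[\cK_0=R\iota_{0*}Rp_*\cL,\qquad\cK_1=R\iota_{1*}Rp_*t_x^*\cL.\]
The bubbling that defines $t_x$ converges to $\iota_1p$ as $c\to0$. Restriction along it therefore defines a map $\cK_0\to\cK_1$. Its fiber $\cR$ is admissible, and $H^i(U^m_k;\cR)=H^i_k(\cL)$.

Let $C$ be a smooth curve missing $*$, the bidisk at $x$ and the arc between them. For $l\geq1$, let $j_l:Z_l\to Z\cap U^m_k$ be the inclusion of the subset where the part of the cycle on $C$ has degree exactly $l$. It contains $N^m_{k-l}\times\Sym^lC$ as an open subset. Near this subset there are no bubbles at $*$, so we may work with framed ideal bundles.

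Let $\cK$ be the direct image of $\cL$ on the framed ideal bundles. Let $\Lambda_l$ be the restriction of $j_l^!(\cK|_Z)$ to $M^m_{k-l}\times\Sym^lC$, and let $\mathrm{pr}$ be the projection to the first factor. For $\zeta\in\Sym^lC$, let $t_\zeta:M^m_{k-l}\to M^m_k$ be the bubbling with $f=w^a$ at each point of multiplicity $a$. Restriction along it gives a map $R\mathrm{pr}_*\Lambda_l\to t_\zeta^*\cL$.

\begin{lemma}\label{strata}
\begin{enumerate}[(i)]
\item The complex $R\mathrm{pr}_*\Lambda_l$ has locally constant cohomology sheaves, in degrees $\geq0$. Its zeroth cohomology sheaf injects into $\prod_\zeta t_\zeta^*\cL$.
\item There is an isomorphism $H^*(Z_l;j_l^!(\cR|_Z))\cong H^*_{k-l}(R\mathrm{pr}_*\Lambda_l)$. If a class on the left maps to the restriction to $Z_l$ of $u\in H^i_k(\cL)$, then its image in $H^i_{k-l}(t_\zeta^*\cL)$ is $t_\zeta^*u$.
\end{enumerate}
\end{lemma}

\begin{proof}
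Local constancy follows from Remark \ref{kunneth} and the compactness of $\Sym^lC$. The sheaf $\mathcal H^0\Lambda_l$ is a subsheaf of the restriction of $\mathcal H^0\cK$. A stalk of the latter consists of sections of $\cL$ over a connected set, by Proposition \ref{local}(iii). So it injects into the fiber of $\cL$ at any point of that set. This proves (i).

Near a point of $Z_l$, use Proposition \ref{local} and group the factors as $X_1\times X_2$. Here $X_1$ belongs to the bubbles on $C$ and $X_2$ contains the other factors. The subsets $Z$ and $Z_l$ are defined by conditions on $X_1$. Let $X_1^\circ\subset X_1$ be the locus where the cycle is empty. Each of $\cK_0$ and $\cK_1$ is the direct image of a locally constant complex on $X_1^\circ\times X_2'$. Here $X_2'\subset X_2$ is the locus where the cycle is empty or equal to $x$, respectively.

Direct image in the second factor commutes with both ordinary and exceptional restriction in the first. Hence $j_l^!(\cK_0|_Z)$ is the direct image of $\Lambda_l$. Likewise $j_l^!(\cK_1|_Z)$ is the direct image of the complex $\Lambda_l'$ on $M^m_{k-l-1}\times\Sym^lC$ that is built in the same way from $t_x^*\cL$.

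Extend $t_x$ to ideal bundles as in Subsection \ref{secstabmaps}. It does not change the bundle near the cycle, so it commutes with the local projections to $X_1$. The complexes $\Lambda_l$ and $\Lambda_l'$ are locally pulled back from $X_1$, so the natural map $t_x^*\Lambda_l\to\Lambda_l'$ is an isomorphism. Under it, the map induced by $\cK_0\to\cK_1$ is restriction along $t_x$. This gives the isomorphism in (ii).

The same argument applies to the ordinary restriction to the slice over $\zeta$. The resulting map $H^i_k(\cL)\to H^i_{k-l}(t_\zeta^*\cL)$ is pullback along the bubblings at $\zeta$ and $x$, which is the map of pairs $t_\zeta$.
\end{proof}

\subsection{Proof of stability}

\begin{proof}[Proof of Theorem \ref{stability}]
We use induction on $i$, starting with the trivial case $i<0$. Choose $k_1$ such that $H^a_k$ vanishes on all local systems for $a<i$ and $k\geq k_1$. For such $k$ the functor $H^i_k$ is left exact on local systems. On a complex in degrees $\geq0$ it depends only on the zeroth cohomology sheaf. So Lemma \ref{strata} gives injections
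\begin{equation}\label{injection}
H^i(Z_l;j_l^!(\cR|_Z))\hookrightarrow\prod_\zeta H^i_{k-l}(t_\zeta^*\cL)\qquad\text{for }k-l\geq k_1.
\end{equation}

We claim that $t_y^*:H^i_k(\cL)\to H^i_{k-1}(t_y^*\cL)$ is injective for all large $k$. Choose $C$ as in Theorem \ref{lefschetz} with $n=i$. We can arrange that it misses $*$, the bidisk at $x$ and the arc. By Lemma \ref{goodprops}(iii), there is an $m_1\geq m$ such that $m_1$-good bundles have charge at least $k_1$.

Suppose that $t_y^*u=0$. By (S3) we have $t_\zeta^*u=0$ for every non-empty $\zeta$. Let $Z'$ be the union of the $Z_l$ with $k-l\geq k_1$. It is open in $Z\cap U^m_k$ and contains $Z\cap U^{m_1}_k$.

Suppose that $u|_{Z'}$ lifts to a class supported on the strata with index $\geq l$, as it does for $l=1$. The restriction of this lift to $H^i(Z_l;j_l^!(\cR|_Z))$ maps to $(t_\zeta^*u)_\zeta=0$, so it vanishes by \eqref{injection}. Hence $u|_{Z'}$ lifts to a class supported on the strata with index $\geq l+1$. After finitely many steps we find $u|_{Z'}=0$. For large $k$, Theorem \ref{lefschetz} shows that $u$ vanishes on $U^{m_1}_k$, and then $u=0$ by Corollary \ref{goodconn}. This proves the claim, say for $k>k_2$.

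By Theorem \ref{stable} and (S4), $t_x$ induces a weak equivalence between the mapping telescopes formed with $t_y$. The pair $(M^m_{k_2},M^m_{k_2-1})$ has the homotopy type of a finite CW pair. So for large $k$ the map
\[t_y^{k-k_2}:(M^m_{k_2},M^m_{k_2-1})\to(M^m_k,M^m_{k-1})\]
can be compressed into $M^m_{k-1}$. It then induces zero on $H^i_k(\cL)$ for every $\cL$. By the claim it is also injective there, so $H^i_k(\cL)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{goodconn} we may replace $M_k$ by $M^m_k$. Theorem \ref{stability} for $i\leq1$ says that for large $k$ the stabilization map is bijective on $\pi_0$ and surjective on $\pi_1$. By Theorem \ref{stable}, $M^m_k$ is then connected, and the colimit of its fundamental groups is $\pi_1\cB_k$.

The group $\pi_1M^m_k$ is finitely generated. The group $\pi_1\cB_k$ is finitely generated nilpotent, hence finitely presented. So the kernel of $\pi_1M^m_k\to\pi_1\cB_k$ is normally generated by finitely many elements, and it dies after finitely many stabilizations. From then on the stabilization maps are isomorphisms on $\pi_1$.

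Theorem \ref{stability} and the relative Hurewicz theorem now show that the stabilization maps are $n$-connected for all large $k$. Then so is the map from $M^m_k$ to the mapping telescope, and Theorem \ref{stable} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{applications}]
For large $k$ the subset $M^m_k\subset M_k$ is dense, smooth, non-empty and connected. With Riemann--Roch this gives (i).

The first statement of (ii) holds because $\cB_k$ classifies the based gauge group. If $G$ is simply connected, then $\pi_1\cB_k\cong\pi_1\cB_0=[S,G]_*$. If $S$ is also simply connected, this group is the cokernel of the map $H^2(S;\pi_3G)\to\pi_4G$ induced by the attaching map of the top cell. The group $\pi_4G$ vanishes unless $G=Sp_{2r}$. In that case it is $\Z/2$ and the map is the square modulo $2$, which vanishes exactly when $S$ is spin.

For (iii), take homotopy orbits for the action of $G$ on the framing. This gives a highly connected map to a component of $\Map(S,BG)$. The action is proper with finite stabilizers, so the source has the rational cohomology of $M_k/G$. Since $BG$ is rationally a product of Eilenberg--MacLane spaces, the cohomology of the target is as stated \cite[Section 2]{AB}.
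\end{proof}

\end{document}
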